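\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[left=1.3in,right=1.3in,top=1.2in,bottom=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\bg}{\overline g}
\newcommand{\eps}{\varepsilon}
\newcommand{\hc}{\hat c}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A short proof of flat corner domination]{A short proof of Gromov's flat corner domination conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
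We give a short proof of Gromov's flat corner domination conjecture for convex polyhedra in all dimensions. The polyhedron is not smoothed, and no boundary value problem is solved. Instead, we add to the Dirac operator on $\R^n$ a potential with one term for each facet. Scalar curvature, mean curvature and dihedral angles then appear as three terms of a single inequality, and the only index needed is that of the harmonic oscillator. The same argument proves the Stoker conjecture.
\end{abstract}
\maketitle

\section{Introduction}

This paper gives a short, self-contained proof of Gromov's flat corner domination conjecture (Theorem \ref{thm:main}), the main theorem of Wang and Xie \cite{WX}. The conjecture belongs to Gromov's program of describing lower scalar curvature bounds by comparison with polyhedra \cite{G1,G2}, and it contains his dihedral extremality and rigidity conjectures. Our argument also yields the Stoker conjecture (Theorem \ref{thm:stoker}).

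Let us fix the terminology. A \emph{convex polyhedron} $P\subset\R^n$, $n\geq2$, is a compact intersection of finitely many closed half-spaces with nonempty interior. Its codimension one faces $F_i$ are called \emph{facets}. Two facets are \emph{adjacent} if they meet in a face of codimension two. Let $\bg$ be a smooth metric on $P$, that is, the restriction of a smooth metric on a neighborhood of $P$, and let $\nu_i$ be the outer unit normal of $F_i$ for $\bg$. We write $\Sc(\bg)$ for the scalar curvature and $H_{\bg}(F_i)$ for the mean curvature, with the sign for which Euclidean balls have positive mean curvature. The dihedral angle $\theta_{ij}(\bg)\in(0,\pi)$ of adjacent facets is given by $\cos\theta_{ij}(\bg)=-\bg(\nu_i,\nu_j)$. The Euclidean metric is denoted by $g$.

\begin{conjecture}[{Gromov \cite[Section 3.18]{G2}}]\label{conj}
Suppose that a smooth metric $\bg$ on a convex polyhedron $P\subset\R^n$ satisfies
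\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc(\bg)\geq0$ on $P$,
\item $H_{\bg}(F_i)\geq0$ on every facet $F_i$,
\item $\theta_{ij}(\bg)\leq\theta_{ij}(g)$ on $F_i\cap F_j$ whenever $F_i$ and $F_j$ are adjacent.
\end{enumerate}
Then $\bg$ is flat, the facets are flat and totally geodesic, and each $x\in P$ has a neighborhood in $(P,\bg)$ isometric to a neighborhood of $x$ in $(P,g)$.
\end{conjecture}

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds in all dimensions. Moreover, under its hypotheses there is an isometry from $(P,\bg)$ onto a convex Euclidean polyhedron that takes each $F_i$ to a facet with the same Euclidean outer normal.
\end{theorem}

Li \cite{Li1,Li2} used minimal hypersurfaces to prove dihedral rigidity for several classes of polyhedra. The approach of Wang, Xie and Yu \cite{WXY,WX} rests on an index theory for manifolds with polyhedral boundary; see \cite{WXY3} for an account in dimension three. Brendle \cite{Br} worked instead on smooth domains approximating $P$ and settled the case of matching angles, and Brendle and Y.~Wang \cite{BW} treated acute angles. Recently Bi \cite{Bi} extended this method to all convex polyhedra. That proof is the simplest one we know of, and it is the closest to ours. It constructs smooth approximating domains and analyzes their second fundamental forms near the codimension two faces. It then builds sphere-valued maps on their boundaries whose differentials are controlled by the mean curvature, solves a boundary value problem on each domain, and absorbs the errors by extension and trace estimates that are uniform in the domain.

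We need none of these steps. Write $P=\bigcap_i\{u_i\leq0\}$ with $u_i$ affine, let $N_i$ be the Euclidean outer unit normals, and extend $\bg$ and $\nu_i$ to $\R^n$. Put
\[
\phi_i=\lambda\max(u_i,0),\qquad \Phi=\sum_i\phi_iN_i,\qquad X=\sum_i\phi_i\nu_i .
\]
Let $D$ be the Dirac operator of $\bg$ and $\hc$ an auxiliary Clifford action. Completing a square shows that $\|Ds+\hc(\Phi)s\|^2$ is at least
\begin{equation}\label{eq:idea}
\int|\nabla s+X\otimes s|^2+\Big(\frac{\Sc(\bg)}4+\sum_i\phi_i\Div\nu_i+\sum_{i,j}\phi_i\phi_j\big(N_i\cdot N_j-\bg(\nu_i,\nu_j)\big)\Big)|s|^2 .
\end{equation}
The three terms in parentheses correspond to the hypotheses (1), (2) and (3). On the other hand, $D+\hc(\Phi)$ can be deformed to the square root of the harmonic oscillator, so it has a zero mode. As $\lambda\to\infty$ this mode concentrates on $P$, and the limit is a parallel section from which we read off the isometry. The inequality \eqref{eq:idea}, which replaces the analysis of the corners, is the new ingredient.

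Several other ingredients come from earlier work. Hypothesis (3) says nothing about facets that meet only in codimension three or more. Near such intersections we contract the normals $N_i$ towards the radial direction at a logarithmic rate. This device appears in Bi's paper \cite[Section 2.3]{Bi}, and we use a linear version of it. Dirac operators with potentials go back to Callias \cite{Ca} and Witten \cite{Wit}, and were applied to scalar and mean curvature comparison by Cecchini and Zeidler \cite{CZ}. That a large potential outside a smooth domain imposes a local boundary condition is known as the infinite mass limit; see \cite{MOP}. The boundary condition that emerges here is the one used in \cite{Lo,WXY,Br}, and the idea of recovering all angles from its linear combinations is from \cite{WX}. We do not use the theorems of these papers.

As in \cite{WX}, we allow the comparison polyhedron to differ from $P$ (Theorem \ref{thm:general}). This gives the following answer to Stoker's question \cite{St}, in which the face angles are the dihedral angles of the facets.

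\begin{theorem}\label{thm:stoker}
Two convex polyhedra in $\R^n$ with the same combinatorial type and the same dihedral angles have the same face angles.
\end{theorem}

This is also a theorem of \cite{WX}. An infinitesimal version in dimension three is due to Mazzeo and Montcouquiol \cite{MM}, and recent purely polyhedral approaches are described in \cite{Win}. We do not treat the extensions in \cite{WX} to more general manifolds with boundary.

Section \ref{sec:dirac} proves \eqref{eq:idea} and constructs approximate zero modes. Section \ref{sec:rigidity} applies these two facts to polyhedra.

\section{Dirac operators with potentials}\label{sec:dirac}

In this section, $\bg$ is a smooth metric on $\R^n$ that equals $g$ outside a compact set. Gradients, divergences, integrals, and the inner product $\langle\cdot,\cdot\rangle$ of tangent vectors refer to $\bg$. The values of $\R^n$-valued maps are measured with the Euclidean product $a\cdot b$. Statements about derivatives of Lipschitz maps hold almost everywhere, and $\|\cdot\|$ is the $L^2$-norm.

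\subsection{The basic inequality}

Let $E$ be the trivial real bundle over $\R^n$ with fiber $\Lambda^*\R^n$ and its standard inner product. Let $\epsilon_k$ be exterior multiplication by the $k$-th standard basis vector and $\iota_k$ its adjoint. The operators $c_k=\epsilon_k-\iota_k$ are skew-symmetric with square $-1$, and the operators $\hc_k=\epsilon_k+\iota_k$ are symmetric with square $1$. Any two distinct ones among these $2n$ operators anticommute.

Apply the Gram--Schmidt process to the coordinate frame to get a $\bg$-orthonormal frame $e_1,\dots,e_n$. For a tangent vector $v$ and $a\in\R^n$, set
\begin{gather*}
c(v)=\sum_k\langle v,e_k\rangle c_k,\qquad \hc(a)=\sum_ka_k\hc_k,\\
\nabla_v=\partial_v+\frac14\sum_{k,l}\langle\nabla_ve_k,e_l\rangle c_kc_l,\qquad D=\sum_kc_k\nabla_{e_k}.
\end{gather*}
Thus $E$ is a bundle of spinors with its spin connection. The connection is metric, it is compatible with $c$, and it commutes with $\hc(a)$ for constant $a$. The operator $D$ is formally self-adjoint, and the Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14\Sc(\bg)$ holds \cite[Theorem II.8.8]{LM}.

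For a Lipschitz map $\Phi\colon\R^n\to\R^n$, put $B_\Phi=D+\hc(\Phi)$. This operator exchanges forms of even and odd degree. We have
\[
D\hc(\Phi)+\hc(\Phi)D=\mathcal R_\Phi:=\sum_kc_k\,\hc\big(d\Phi(e_k)\big).
\]
Hence every compactly supported $H^1$-section $s$ satisfies
\begin{equation}\label{eq:weitz}
\|B_\Phi s\|^2=\int|\nabla s|^2+\Big(\frac{\Sc(\bg)}4+|\Phi|^2\Big)|s|^2+\langle\mathcal R_\Phi s,s\rangle .
\end{equation}
For a vector field $X$, we write $\nabla^X_vs=\nabla_vs+\langle X,v\rangle s$.

\begin{lemma}\label{lem:basic}
Let $U\subset\R^n$ be bounded and open, let $u_1,\dots,u_m$ be nonconstant affine functions, and let $M_i\colon U\cap\{u_i\geq0\}\to S^{n-1}$ be Lipschitz maps. For $\lambda>0$, define on $U$
\begin{equation}\label{eq:data}
\nu_i=\frac{\grad u_i}{|\grad u_i|},\quad \phi_i=\lambda\max(u_i,0),\quad \Phi=\sum_i\phi_iM_i,\quad X=\sum_i\phi_i\nu_i .
\end{equation}
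Then $\|B_\Phi s\|^2\geq\int|\nabla^Xs|^2+V|s|^2$ for every $H^1$-section $s$ with compact support in $U$, where
\[
V=\frac{\Sc(\bg)}4+\sum_i\phi_i\big(\Div\nu_i-n|dM_i|\big)+\sum_{i\neq j}\phi_i\phi_j\big(M_i\cdot M_j-\langle\nu_i,\nu_j\rangle\big).
\]
\end{lemma}

\begin{proof}
Since $|\nabla^Xs|^2=|\nabla s|^2+X(|s|^2)+|X|^2|s|^2$, integration by parts gives
\[
\int|\nabla s|^2=\int|\nabla^Xs|^2+\big(\Div X-|X|^2\big)|s|^2 .
\]
Since $\grad\phi_i$ is a nonnegative multiple of $\nu_i$,
\[
\Div X=\sum_i\big(|\grad\phi_i|+\phi_i\Div\nu_i\big).
\]
Moreover, $\mathcal R_\Phi=\sum_i\big(c(\grad\phi_i)\hc(M_i)+\phi_i\mathcal R_{M_i}\big)$, so that
\[
\langle\mathcal R_\Phi s,s\rangle\geq-\sum_i\big(|\grad\phi_i|+n\phi_i|dM_i|\big)|s|^2 .
\]
Insert these three formulas into \eqref{eq:weitz}. The terms $|\grad\phi_i|$ cancel, and $|\Phi|^2-|X|^2$ is the last sum in $V$.
\end{proof}

\subsection{Approximate zero modes}

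The next lemma is the standard localization argument for a Witten deformation \cite{Wit}. It is the only place where an index is used.

\begin{lemma}\label{lem:modes}
Let $\Phi\colon\R^n\to\R^n$ be Lipschitz, with $\Phi(x)=x$ outside a compact set, and let $U$ be an open neighborhood of $\Phi^{-1}(0)$. For every $\eps>0$ there are $\lambda>0$ and an $H^1$-section $s$ with compact support in $U$ such that $\|s\|=1$ and $\|B_{\lambda\Phi}s\|^2\leq\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of sections $s\in H^1(\R^n,E)$ with $|x|s\in L^2$. It embeds compactly in $L^2$, and compactly supported sections are dense in it. By \eqref{eq:weitz}, there is a constant $C$ such that
\begin{equation}\label{eq:crude}
\|\nabla s\|^2+\lambda^2\big\||\Phi|s\big\|^2\leq\|B_{\lambda\Phi}s\|^2+C\lambda\|s\|^2\qquad(s\in\mathcal H,\ \lambda\geq1).
\end{equation}
Fix $\lambda\geq1$. By \eqref{eq:crude} and the compact embedding, $B_{\lambda\Phi}\colon\mathcal H^{\mathrm{even}}\to (L^2)^{\mathrm{odd}}$ has finite-dimensional kernel and closed range. The same holds for the metrics $(1-t)\bg+tg$ and the maps $(1-t)\Phi+tx$, $0\leq t\leq1$. The coefficients change only on a fixed compact set, so the resulting path of operators is norm continuous. Among bounded operators with finite-dimensional kernel and closed range, the index (with values in $\mathbb Z\cup\{-\infty\}$) is locally constant \cite[Theorem 19.1.5]{Ho}. We may therefore compute it at $t=1$.

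For the operator $B$ at $t=1$, we have $B^2=-\sum_k\partial_k^2+\lambda^2|x|^2+\lambda(2p-n)$ on forms of degree $p$. The Hermite functions give an orthonormal basis of eigenforms, with eigenvalues $2\lambda(p+q)$, $q=0,1,2,\dots$. The kernel of $B$ is spanned by the $0$-form $e^{-\lambda|x|^2/2}$. Each odd eigenform $\omega$ is a multiple of $B(B\omega)$, so the closed range of $B$ contains all odd forms. Thus the index is $1$.

Consequently there is $\sigma_\lambda\in\mathcal H$ with $\|\sigma_\lambda\|=1$ and $B_{\lambda\Phi}\sigma_\lambda=0$. By \eqref{eq:crude}, $\||\Phi|\sigma_\lambda\|^2\leq C/\lambda$. Choose $\zeta\in C_c^\infty(U)$ equal to $1$ near $\Phi^{-1}(0)$. On the support of $1-\zeta$ the function $|\Phi|$ has a positive lower bound, so $\sigma_\lambda\to0$ in $L^2$ there as $\lambda\to\infty$. Hence $\|\zeta\sigma_\lambda\|\to1$ and $B_{\lambda\Phi}(\zeta\sigma_\lambda)=c(\grad\zeta)\sigma_\lambda\to0$ in $L^2$. Take $s=\zeta\sigma_\lambda/\|\zeta\sigma_\lambda\|$ with $\lambda$ large.
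\end{proof}

\section{Dihedral rigidity of convex polyhedra}\label{sec:rigidity}

In this section we prove the following theorem and deduce Theorems \ref{thm:main} and \ref{thm:stoker} from it. Theorem \ref{thm:main} needs only the case $Q=P$.

\begin{theorem}\label{thm:general}
Let $P,Q\subset\R^n$ be convex polyhedra of the same combinatorial type, with corresponding facets $F_i$ and $G_i$. Let $N_i$ be the Euclidean outer unit normal of $G_i$. Suppose that a smooth metric $\bg$ on $P$ satisfies
\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc(\bg)\geq0$ on $P$,
\item $H_{\bg}(F_i)\geq0$ on every facet $F_i$,
\item for adjacent facets, $\theta_{ij}(\bg)$ is nowhere larger than the Euclidean dihedral angle between $G_i$ and $G_j$.
\end{enumerate}
Then there are numbers $b_i$ and an isometry $\Theta$ from $(P,\bg)$ onto the Euclidean polyhedron $P'=\bigcap_i\{y: N_i\cdot y\leq b_i\}$ such that $\Theta(F_i)=P'\cap\{y:N_i\cdot y=b_i\}$.
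\end{theorem}

\subsection{The potential}

Translate $P$ and $Q$ so that both contain the origin in their interiors, and extend $\bg$ to a metric on $\R^n$ that is Euclidean outside a compact set. Let $u_i$ be the affine function with $u_i=0$ on $F_i$ and $u_i(0)=-1$, and define $\nu_i$ on $\R^n$ by \eqref{eq:data}. Hypotheses (2) and (3) become
\begin{equation}\label{eq:hyp}
\begin{gathered}
\Div\nu_i\geq0\ \text{ on }F_i,\\
|N_i-N_j|\leq|\nu_i-\nu_j|\ \text{ on }F_i\cap F_j\text{ if $F_i$, $F_j$ are adjacent}.
\end{gathered}
\end{equation}
Put $u=\max_iu_i$, and for $t>0$ let
\[
U_t=\{u<t\},\qquad A_i(t)=\{u\leq t,\ u_i\geq-t\}.
\]
As $t\downarrow0$, the compact sets $\overline{U_t}$, $A_i(t)$ and $A_i(t)\cap A_j(t)$ decrease to $P$, $F_i$ and $F_i\cap F_j$. So a strict inequality between continuous functions on one of the latter sets persists on the former for all small $t$.

We need a smooth map $\xi\colon\R^n\to\R^n$ such that
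\begin{equation}\label{eq:xi}
\xi\cdot N_i>0\text{ on }F_i,\qquad \xi\neq0\text{ outside }P,\qquad \xi(x)=x\text{ for large }|x|.
\end{equation}
If $Q=P$, take $\xi(x)=x$. In general, barycentric subdivision gives a homeomorphism $f\colon\partial P\to\partial Q$ with $f(F_i)=G_i$, so that $f\cdot N_i>0$ on $F_i$. Reflecting $Q$ does not affect the theorem, so we may assume that $f$ preserves orientation. By Hopf's degree theorem, $f$ is then homotopic in $\R^n\setminus\{0\}$ to the inclusion of $\partial P$. Hence $f$ extends to a continuous map on $\R^n$ satisfying \eqref{eq:xi}, and convolution with a radial mollifier of small support gives $\xi$.

Fix $t_0,\kappa>0$ with $\xi\cdot N_i\geq\kappa$ on $A_i(t_0)$ for all $i$. From now on, $C,C_1,C_2,\dots$ denote positive constants that depend only on the choices made so far. In particular, they do not depend on the parameters $\eps,t,\lambda$ below.

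Let $Z$ be the union of the sets $F_i\cap F_j$ over all pairs of distinct nonadjacent facets. For $0<\eps<1$, define
\[
r=\min\big\{\tfrac12,\ e^{-1/\eps^2}+\dist(\cdot,Z)\big\},\qquad \tau=\eps\log\frac1r,\qquad M_i=\frac{N_i+\tau\xi}{|N_i+\tau\xi|}\ \text{ on }A_i(t_0).
\]
Here $\dist$ is the Euclidean distance, and $r=\frac12$ if $Z$ is empty, as it is when $P$ is simple. The maps $M_i$ are well defined and Lipschitz, because
\begin{equation}\label{eq:length}
|N_i+\tau\xi|\geq(N_i+\tau\xi)\cdot N_i\geq1+\kappa\tau .
\end{equation}

\begin{lemma}\label{lem:normals}
For all sufficiently small $\eps$, the following hold.
\begin{enumerate}[label=$(\alph*)$]
\item $M_i\cdot\xi>0$ and $|M_i-N_i|+|dM_i|\leq C\eps/r$ on $A_i(t_0)$.
\item $M_i\cdot M_j>\langle\nu_i,\nu_j\rangle$ on $F_i\cap F_j$ for all $i\neq j$, adjacent or not.
\item $\int_Pr^{-2}|s|^2\leq C\int_P\big(|\nabla s|^2+|s|^2\big)$ for all $s\in H^1(P,E)$.
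\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:length}, $\xi\cdot N_i>0$, $0<\tau\leq\eps/r$ and $|d\tau|\leq C\eps/r$.

For unit vectors $a,b$ and $\alpha,\beta>0$ we have $|\alpha a-\beta b|^2=(\alpha-\beta)^2+\alpha\beta|a-b|^2$. Applying this to $N_i+\tau\xi$ and $N_j+\tau\xi$ and using \eqref{eq:length}, we get
\[
|M_i-M_j|\leq\frac{|N_i-N_j|}{1+\kappa\tau}\qquad\text{on }F_i\cap F_j .
\]
If $F_i$ and $F_j$ are adjacent, the right side is less than $|\nu_i-\nu_j|$ by \eqref{eq:hyp}. Otherwise $F_i\cap F_j\subset Z$, where $\tau=1/\eps$, and the right side is at most $2\eps/\kappa$. Since $du_i$ is not a positive multiple of $du_j$, the function $|\nu_i-\nu_j|$ has a positive minimum on $P$. So for small $\eps$ we have $|M_i-M_j|<|\nu_i-\nu_j|$ in both cases, which is (b).

The set $Z$ lies in a finite union of affine subspaces $L$ of codimension three, and $r^{-2}\leq4+\sum_L\dist(\cdot,L)^{-2}$. Hardy's inequality in $\R^3$, applied on the slices orthogonal to $L$, gives $\int\dist(\cdot,L)^{-2}w^2\leq4\int|dw|^2$ for $w\in H^1(\R^n)$ in the Euclidean metric. Since $P$ is a Lipschitz domain, there is a bounded extension operator $H^1(P)\to H^1(\R^n)$. Applying it to the components of $s$ proves (c).
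\end{proof}

\subsection{A parallel section}

We now apply Lemma \ref{lem:basic} to these maps $M_i$. Let $\phi_i$, $\Phi$ and $X$ be as in \eqref{eq:data}, and note that they all vanish on $P$.

\begin{proposition}\label{prop:estimate}
For every sufficiently small $\eps$ there is $t\in(0,t_0)$ such that, for all $\lambda>0$ and all $H^1$-sections $s$ with compact support in $U=U_t$,
\[
\int_U|\nabla^Xs|^2+\int_{U\setminus P}|s|^2\leq C\|B_\Phi s\|^2+C\eps\int_P|s|^2 .
\]
\end{proposition}

\begin{proof}
By hypothesis (1), \eqref{eq:hyp} and Lemma \ref{lem:normals}(b), for all small $t$ we have $\Sc(\bg)>-\eps$ on $U_t$, $\Div\nu_i>-\eps$ on $A_i(t)$, and $M_i\cdot M_j>\langle\nu_i,\nu_j\rangle$ on $A_i(t)\cap A_j(t)$ for $i\neq j$. On $U$ the function $\phi_i$ vanishes outside $A_i(t)$. So Lemmas \ref{lem:basic} and \ref{lem:normals}(a) give
\begin{equation}\label{eq:first}
\int_U|\nabla^Xs|^2\leq\|B_\Phi s\|^2+\eps\int_U|s|^2+C_1\eps\int_U\frac1r\sum_i\phi_i|s|^2 .
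\end{equation}

One integration by parts controls both the last term and the mass of $s$ outside $P$. Let $Y=\sum_kx_k\partial_k$. Then $Yu_i=1+u_i$ and $Yu=1+u$. In particular, on $U$,
\[
\langle X,Y\rangle=\sum_i\phi_i\frac{1+u_i}{|\grad u_i|}\geq\frac1{C_2}\sum_i\phi_i .
\]
We have $Y(|s|^2)=2\langle\nabla^X_Ys,s\rangle-2\langle X,Y\rangle|s|^2$. For a Lipschitz function $\psi\geq0$ on $U$, the identity $\int_U\Div(\psi|s|^2Y)=0$ therefore gives
\begin{align*}
\int_U\big(2\psi\langle X,Y\rangle-Y\psi\big)|s|^2&=\int_U2\psi\langle\nabla^X_Ys,s\rangle+\psi(\Div Y)|s|^2\\
&\leq\frac12\int_U|\nabla^Xs|^2+C\int_U(\psi+\psi^2)|s|^2 .
\end{align*}
Take
\[
\psi=\frac{C_1C_2\,\eps}{r}+\eps\Big(1-\frac{\max(u,0)}t\Big).
\]
Then $\psi+\psi^2\leq C\eps r^{-2}$ and $-Y\psi\geq(\eps/t)\mathbf 1_{U\setminus P}-C\eps r^{-2}$. It follows that
\[
C_1\eps\int_U\frac1r\sum_i\phi_i|s|^2+\frac\eps t\int_{U\setminus P}|s|^2\leq\frac12\int_U|\nabla^Xs|^2+C\eps\int_Ur^{-2}|s|^2 .
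\]
Adding this to \eqref{eq:first}, we obtain
\[
\frac12\int_U|\nabla^Xs|^2+\frac\eps t\int_{U\setminus P}|s|^2\leq\|B_\Phi s\|^2+C_3\eps\int_Ur^{-2}|s|^2 .
\]
Since $r\geq e^{-1/\eps^2}$ and $C_3$ does not depend on $t$, we can choose $t$ so small that $\eps/t\geq1+C_3\eps r^{-2}$ everywhere. Then
\[
\frac12\int_U|\nabla^Xs|^2+\int_{U\setminus P}|s|^2\leq\|B_\Phi s\|^2+C_3\eps\int_Pr^{-2}|s|^2 .
\]
Finally, apply Lemma \ref{lem:normals}(c). As $\nabla^X=\nabla$ on $P$, the resulting term $C\eps\int_P|\nabla s|^2$ is absorbed by the left side when $\eps$ is small.
\end{proof}

\begin{proposition}\label{prop:parallel}
There is a smooth parallel section $s$ of $E$ over $P$ with $|s|=1$ such that $c(\nu_i)s=\hc(N_i)s$ on $F_i$ for every $i$.
\end{proposition}

\begin{proof}
Given a small $\eps$, let $U$ be as in Proposition \ref{prop:estimate}. Choose $\beta\in C_c^\infty(U_{t_0})$ with $0\leq\beta\leq1$ and $\beta=1$ on $U$, and set
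\[
\Phi_0=\beta\sum_i\max(u_i,0)M_i+(1-\beta)\xi .
\]
This Lipschitz map is the identity outside a compact set. It has no zeros outside $P$, because $\Phi_0\cdot\xi>0$ there by \eqref{eq:xi} and Lemma \ref{lem:normals}(a). Also $\lambda\Phi_0=\Phi$ on $U$. By Lemma \ref{lem:modes} and Proposition \ref{prop:estimate}, there are $\lambda=\lambda(\eps)$ and a section $s_\eps$ with compact support in $U$ such that
\begin{equation}\label{eq:small}
\|s_\eps\|=1,\qquad \|B_\Phi s_\eps\|^2+\|\nabla^Xs_\eps\|^2+\int_{\R^n\setminus P}|s_\eps|^2\leq C\eps .
\end{equation}
Recall that $\nabla^X=\nabla$ on $P$. By Rellich's theorem on $P$, along some sequence $\eps\to0$ we have $s_\eps\to\mathbf 1_Ps$ in $L^2(\R^n)$, where $s\in H^1(P,E)$ is nonzero and $\nabla s=0$. Such a section is smooth in the interior. It is given by parallel transport along rays from the origin, so it is smooth up to the boundary.

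Take a point in the relative interior of $F_i$, and a ball $O\subset A_i(t_0)$ around it such that $u_j<0$ on $\overline O$ for all $j\neq i$. On $O$ we have $\Phi=\phi_iM_i$ and $X=\phi_i\nu_i$. The terms containing $\phi_i$ cancel in the following combination, so \eqref{eq:small} gives
\[
Ds_\eps-\hc(M_i)\nabla_{\nu_i}s_\eps=B_\Phi s_\eps-\hc(M_i)\nabla^X_{\nu_i}s_\eps\longrightarrow0\quad\text{in }L^2(O).
\]
Since $\overline O$ is disjoint from $Z$, Lemma \ref{lem:normals}(a) shows that $M_i\to N_i$ in $W^{1,\infty}(O)$. We can thus pass to the limit in the sense of distributions:
\[
\big(D-\hc(N_i)\nabla_{\nu_i}\big)(\mathbf 1_Ps)=0\quad\text{on }O.
\]
As $s$ is parallel, the left side is $\big(\hc(N_i)-c(\nu_i)\big)s$ times the surface measure of $F_i$. This proves the boundary identity on the relative interior of $F_i$, and by continuity on all of $F_i$. Finally, $|s|$ is a nonzero constant, which we scale to $1$.
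\end{proof}

\subsection{Gromov's flat corner domination conjecture}

It remains to turn the parallel section into an isometry.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $s$ be as in Proposition \ref{prop:parallel}. For $a\in\R^n$, define a vector field $W_a$ on $P$ by
\[
\langle W_a,v\rangle=\langle\hc(a)s,c(v)s\rangle\qquad\text{for all tangent vectors }v.
\]
It is parallel and depends linearly on $a$. On $F_i$ we have $\langle W_{N_i},v\rangle=\langle c(\nu_i)s,c(v)s\rangle=\langle\nu_i,v\rangle$, that is,
\begin{equation}\label{eq:W}
W_{N_i}=\nu_i\quad\text{on }F_i .
\end{equation}
So for $a=N_i$ the parallel section $c(W_a)s-\hc(a)s$ vanishes on $F_i$, and hence on $P$. The $N_i$ span $\R^n$, so it vanishes for every $a$. Taking norms gives $|W_a|=|a|$.

Parallel $1$-forms are closed and $P$ is convex. Hence there is a smooth map $\Theta\colon P\to\R^n$ with $\grad(a\cdot\Theta)=W_a$ for all $a$. Since $a\mapsto W_a$ is a linear isometry at every point, $\Theta^*g=\bg$. By \eqref{eq:W}, the function $N_i\cdot\Theta$ equals a constant $b_i$ on $F_i$.

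We claim that $N_i\cdot\Theta<b_i$ on $P\setminus F_i$. Let $x$ be a maximum point of $N_i\cdot\Theta$ on $P$, and let $I=\{j:x\in F_j\}$. At $x$, the gradient $W_{N_i}$ is a nonnegative combination of the outer normals $\nu_j=W_{N_j}$, $j\in I$. So $N_i$ is a nonnegative combination of the $N_j$, $j\in I$. It follows that $y\mapsto N_i\cdot y$ attains its maximum over $Q$ at every point of $\bigcap_{j\in I}G_j$, which means that $\bigcap_{j\in I}G_j\subset G_i$. As $P$ and $Q$ have the same combinatorial type, $x\in\bigcap_{j\in I}F_j\subset F_i$. This proves the claim.

Thus $\Theta$ maps the interior of $P$ into the interior of $P'$, and $\partial P$ into $\partial P'$. The map between the interiors is a proper local diffeomorphism, hence a covering, hence a diffeomorphism because $P'$ is convex. Its inverse has bounded derivative on a convex set, so it is Lipschitz. By continuity and compactness, $\Theta\colon P\to P'$ is a bijection, and therefore an isometry. The description of $\Theta(F_i)$ follows from the claim.
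\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general} with $Q=P$. The isometry $\Theta$ shows that $\bg$ is flat and that the facets are flat and totally geodesic. Let $x\in P$ and $I=\{i:x\in F_i\}$. Near $x$, the polyhedron $P$ is a translate of the cone $\{y:N_i\cdot y\leq0\text{ for all }i\in I\}$ with apex at $x$. Near $\Theta(x)$, the polyhedron $P'$ is a translate of the same cone with apex at $\Theta(x)$. So $\Theta$ followed by a translation is the required local isometry from $(P,\bg)$ to $(P,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stoker}]
Call the polyhedra $P$ and $Q$, and apply Theorem \ref{thm:general} with $\bg=g$. Then $\Theta$ is a Euclidean motion, and its linear part takes the outer normal of each $F_i$ to $N_i$. The facets of $G_i$ are the faces $G_i\cap G_j$ with $G_j$ adjacent to $G_i$, and their outer normals are the normalized projections of the $N_j$ to $N_i^\perp$. The same description holds for $F_i$. Hence $F_i$ and $G_i$ have the same dihedral angles.
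\end{proof}

\end{document}
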